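\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Solution of the Monge-Amp\`ere Equation in Infinite Volume\\ for log-concave measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
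We solve the Monge problem, for the quadratic cost per site, between any stationary random field of finite entropy on $\Z^d$ and any stationary log-concave field with absolutely continuous spectrum. Such measures are in general mutually singular and at infinite Cameron-Martin distance. When the source is white noise, the transport map is a strong solution of a Monge-Amp\`ere equation in which the Fuglede-Kadison determinant replaces the Carleman-Fredholm determinant. We also show that a log-concave field is Bernoulli if and only if its spectrum is absolutely continuous, and that Wiener's conjecture on causal representations is true for log-concave processes.
\end{abstract}

\section{Introduction}

Monge asked in 1781 for the cheapest map carrying one distribution of mass onto another. For the quadratic cost on $\R^n$ the answer is due to Brenier \cite{Bre}: if the source has a density, then the optimal coupling is unique and lies on the graph of the gradient of a convex function. McCann \cite{Mc} showed that this function solves the Monge-Amp\`ere equation almost everywhere.

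Feyel and \"Ust\"unel \cite{FU1} extended Brenier's theorem to the Wiener space, with the squared Cameron-Martin norm as cost. In \cite{FU2}, which is our starting point, they solved the Monge-Amp\`ere equation there for log-concave densities; see also \cite{FU3}. Their proof combines Caffarelli's contraction theorem with the concavity of the logarithm of the Carleman-Fredholm determinant. Bogachev and Kolesnikov \cite{BK} and Fang and Nolot \cite{FN} later replaced log-concavity by Sobolev conditions on the density.

This theory concerns measures at finite distance from each other. It therefore leaves out stationary processes and the infinite volume measures of statistical physics. Two distinct stationary measures on $\R^{\Z^d}$ are always at infinite Cameron-Martin distance, and if they are ergodic they are mutually singular. What has to be minimized is the cost per site,
\begin{equation}\label{cost}
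d^2(\rho,\nu)=\inf E|X_0-Y_0|^2,
\end{equation}
over jointly stationary $(X,Y)$ with marginals $\rho$ and $\nu$. This version of Ornstein's distance was introduced by Gray, Neuhoff and Shields \cite{GNS}, who computed it for Gaussian processes. R\"uschendorf and Sei \cite{RS} gave a sufficient condition for a stationary coupling to be optimal. The closest earlier work is that of Kolesnikov and Zaev \cite{KZ}, who obtained optimal maps for a certain class of stationary Gibbs measures. A general theorem meets an obstruction which has no analogue at finite distance: a stationary image of white noise is a Bernoulli system. Thus a Brenier theorem for \eqref{cost} has to contain a theorem of ergodic theory.

In this paper we solve the problem for log-concave targets. We assume no Gibbs structure, smoothness, uniform convexity or decay of correlations. Our main result, Theorem \ref{monge}, is the following. If $\rho$ has finite entropy per site, or only full information dimension, and if $\nu$ is log-concave with absolutely continuous spectrum, then \eqref{cost} has a unique minimizer, and it is the graph of a stationary map $T$. This map is the limit of the finite dimensional Brenier maps.

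In Section \ref{sec-polar} we show that the spectral hypothesis is necessary when $\rho$ is the white noise measure $\mu$, and we describe the optimal coupling when it fails. We find that every log-concave field is the sum of two independent linear filters of itself, one Bernoulli and the other of zero entropy. This extends a classical theorem on Gaussian processes \cite{Orn}. In Section \ref{sec-MA} we prove that the map from $\mu$ to $\nu$ has Sobolev derivatives, that they form a positive random operator $J$ on $\ell^2$, and that
$$
\tau(\log J)=h(\nu)-h(\mu),
$$
where $\tau$ is the trace per site and $h$ is the entropy per site. This is the Monge-Amp\`ere equation in infinite volume. For Gaussian $\nu$ it reduces to the Kolmogorov-Szeg\H o formula. Section \ref{sec-causal} treats the counterpart of the It\^o solutions of \cite{FU2}. Wiener \cite{Wie} conjectured that a stationary process with trivial remote past is a causal function of independent variables. This is false in general (see \cite{Ros}), and we prove it for log-concave processes.

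The main difficulty is that the finite dimensional Brenier maps converge only in law for soft reasons, and a limit of graphs need not be a graph. We overcome it in Section \ref{sec-near} by proving, uniformly in the dimension, that all nearly optimal couplings to a log-concave measure are close to each other. For uniformly convex potentials, Kolesnikov \cite{Kol} compared transport maps by means of relative entropy, and we borrow this idea. To dispense with uniform convexity we use the recent proof of the Kannan-Lov\'asz-Simonovits conjecture \cite{BKL,BaK}. It enters only in Lemma \ref{variance}, and only for quadratic polynomials. Singular measures without stationarity are not treated here.

\section{Preliminaries and notations}

Fix $d,m\ge1$. Let $W=(\R^m)^{\Z^d}$, with the shifts $(\theta^lx)_j=x_{j+l}$, and let $\mu$ be the product of standard Gaussian measures on $W$. We write $\mu_n$ for the standard Gaussian measure on $\R^n$. A \emph{field} is a shift invariant probability measure on $W$ with $\int|x_0|^2<\infty$. A \emph{joining} of two fields is a shift invariant coupling, and a map of $W$ is \emph{stationary} if it commutes with the shifts. The letter $B$ denotes a cube $\{1,\dots,\ell\}^d$, and limits in $B$ are taken as $\ell\to\infty$. The marginal of $\nu$ on $B$ is $\nu_B$, a measure on $\R^n$ with $n=m|B|$. The \emph{spectral measure} of a field is the matrix valued measure on the torus whose Fourier coefficients are the covariances of $x_j$ and $x_0$. Its density with respect to the normalized Haar measure, if it exists, is denoted by $f$.

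A probability measure on $\R^n$ is \emph{log-concave} if it has a log-concave density on some affine subspace. This class is stable under products, affine images and weak limits. A field is log-concave if all the $\nu_B$ are. Examples are Gaussian fields, stationary limits of Gibbs measures with convex Hamiltonians (of any range, hard constraints being allowed), and linear filters of these. Translations do not affect our problems, so log-concave fields are taken to be centered.

We use the same letter for a measure on $\R^n$ and for its density. The relative entropy is $H(\cdot|\cdot)$, and $h(\lambda)=-\int\lambda\log\lambda$, with the value $-\infty$ if there is no density. For a field, subadditivity gives
$$
h(\rho):=\lim_B\frac{h(\rho_B)}{|B|}=\inf_B\frac{h(\rho_B)}{|B|}\in[-\infty,\infty).
$$
If $X$ has law $\rho$, on $\R^n$ or on $W$, then $\rho^s$ is the law of $X+\sqrt s\,Z$, where $Z$ is an independent standard Gaussian vector. We have $h(\rho^s)\ge h(\rho)$. On $\R^n$, for $s>0$, the density $\rho^s$ is smooth and positive, and $-\nabla^2\log\rho^s\le 1/s$.

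For random vectors and measures on $\R^n$ we use the normalized quantities
$$
\ip{\xi}{\xi'}=\frac1nE[\xi\cdot\xi'],\qquad \|\xi\|^2=\ip\xi\xi,\qquad m_2(\lambda)=\frac1n\int|y|^2d\lambda .
$$
We let $c(\rho,\nu)$ be the maximum of $\ip XY$ over the couplings of $\rho$ and $\nu$. The maximizers are the optimal couplings for the quadratic cost.

A \emph{convex gradient} is the gradient $R$ of a convex function on $\R^n$, and $DR$ is its Alexandrov derivative. A Borel map $R$ is \emph{triangular} if $R_k$ depends only on $x_1,\dots,x_k$ and is nondecreasing in $x_k$. In that case $\det DR$ means $\prod_k\partial_kR_k$. We shall use the following known results.

\begin{itemize}
\item[(A)] \cite{Bre,Mc,AGS,BKM} Let $\lambda$ have a positive density and a finite second moment. The optimal coupling of $\lambda$ and $\nu$, where $m_2(\nu)<\infty$, is given by a convex gradient, the Brenier map. This map depends continuously in $L^2(\lambda)$ on $\nu$, for the Wasserstein distance. Every square integrable convex gradient is a Brenier map. If $R$ is a convex gradient or is triangular, then $R_\#\lambda$ has a density if and only if $\det DR>0$ a.e., and in that case
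$$
(R_\#\lambda)(R(x))\,\det DR(x)=\lambda(x)\quad\text{a.e.}
$$
\item[(B)] \cite{Caf,CP,CF} The Brenier map between smooth positive densities $e^{-V}$ and $e^{-V'}$ on $\R^n$ is a smooth diffeomorphism. If $\nabla^2V\le\beta$ and $\nabla^2V'\ge\alpha>0$, it is $\sqrt{\beta/\alpha}$-Lipschitz.
\item[(C)] \cite{BKL,BaK} There is a universal $\kappa\ge1$ such that $\Var_\nu g\le\kappa\int|\nabla g|^2d\nu$ for every log-concave $\nu$ with identity covariance and every locally Lipschitz $g$. By a linear change of variables, if $Y$ is centered and log-concave with covariance $A$, and $Q$ is symmetric, then
\begin{equation}\label{quad}
\Var(QY\cdot Y)\le4\kappa\,\|A^{1/2}QA^{1/2}\|_{HS}^2 .
\end{equation}
\item[(D)] If $Y$ has a log-concave density $\nu$ on $\R^n$, then $h(\nu)\ge\frac12\log\det\Cov(\nu)-Cn$ by the slicing theorem \cite{KL}, and $\Var(\log\nu(Y))\le Cn$ by \cite{BM}. Here $C$ is universal.
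\item[(E)] Factors of $\mu$ have absolutely continuous spectrum and are Bernoulli, that is, isomorphic to i.i.d.\ fields \cite{Orn,OW}. A field with singular spectral measure has zero Kolmogorov-Sinai entropy \cite{Kam,Hay}. Hence its only joining with a factor of $\mu$ is the product \cite{GTW}; the non-ergodic case follows by ergodic decomposition.
\end{itemize}

Finally, let $K$ be a positive self-adjoint operator on $\ell^2(\Z^d;\mathbb C^m)$ whose form domain contains the finitely supported sequences, and let $K_B$ be its compression to $B$. Jensen's inequality, applied to each vector of an eigenbasis of $K_B$, gives
\begin{equation}\label{jensen}
\log\det K_B\ge\sum_{j\in B}\tr(\log K)_{jj}.
\end{equation}
Together with (D), this shows that a log-concave field with spectral density $f$ satisfies
\begin{equation}\label{szego}
h(\nu^s)\ge\frac12\int\log\det(f+s)-Cm,\qquad s\ge0 .
\end{equation}

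\section{Nearly optimal couplings in high dimension}\label{sec-near}

\begin{definition}
A family $\cN$ of centered log-concave measures, on spaces $\R^n$ of varying dimension, is \emph{admissible} if
$$
\Theta(K):=\sup_{\nu\in\cN}\frac1n\Tr\big(A_\nu\,\mathbf 1_{\{A_\nu>K\}}\big)\longrightarrow0\quad\text{as }K\to\infty,
$$
where $A_\nu$ is the covariance matrix of $\nu$.
\end{definition}

For instance, the isotropic log-concave measures of all dimensions form an admissible family. If $\cN$ is admissible, then $m_2$ is bounded on $\cN$, and $\{\nu^r:\nu\in\cN,\ 0\le r\le1\}$ is admissible too. We always assume that $\cN$ has been enlarged in this way.

\begin{theorem}\label{near}
Let $\cN$ be admissible and let $M,\eps>0$. There exists $\eta>0$ such that the following holds in every dimension $n$. Let $\nu\in\cN$, let $m_2(\rho)\le M$, and suppose that for some $s\in(0,\eta)$
\begin{equation}\label{dim}
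h(\rho^s)\ge-\eta\,n\log(1/s).
\end{equation}
If $X$ has law $\rho$, if $Y$ and $Y'$ have law $\nu$, and if both $\ip XY$ and $\ip X{Y'}$ exceed $c(\rho,\nu)-\eta\sqrt s$, then $\|Y-Y'\|\le\eps$.
\end{theorem}

Two lemmas precede the proof. The first says that the second moment of a log-concave measure cannot be lowered by a fixed proportion without paying an entropy of order $n$. Its proof plays a differential inequality for the covariance against the Brascamp-Lieb bound. This device comes from the work of Chen \cite{Chen} and Guan \cite{Guan} on stochastic localization. For $t\ge0$ we denote by $\hat\nu_t$ the probability measure proportional to $e^{-t|y|^2/2}\nu$.

\begin{lemma}\label{variance}
Let $\cN$ be admissible. There is a concave nondecreasing function $\omega$, with $\omega(0+)=0$, such that for all $\nu\in\cN$ and all probability measures $\lambda$,
$$
m_2(\lambda)\ge m_2(\nu)-\omega\big(H(\lambda|\nu)/n\big).
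$$
\end{lemma}

\begin{proof}
First let $\nu$ be any symmetric log-concave measure on $\R^n$ with covariance at most $I$. We claim that, with a universal $C$,
\begin{equation}\label{lower}
\int|y|^2d\lambda\ge\int|y|^2d\nu-C\sqrt{nH(\lambda|\nu)} .
\end{equation}
Restricting to the span of the support, we may assume that $\nu$ has a density. The measure $\hat\nu_t$ is symmetric and log-concave. Its covariance $A_t$ is smooth in $t\ge0$, and $A_t\le1/t$ by the Brascamp-Lieb inequality. Put
$$
\phi(a)=(\log_+a)^2,\qquad u(t)=\big(\Tr\phi(A_t)\big)^{1/2}=\|\log_+A_t\|_{HS}.
$$
Then $u$ is locally Lipschitz and $u(0)=0$. Since $a\phi'(a)=2\log_+a$, the Cauchy-Schwarz inequality and \eqref{quad} give
$$
(u^2)'=\Tr\big(\phi'(A_t)A_t'\big)=-\tfrac12\Cov_{\hat\nu_t}\big(\phi'(A_t)y\cdot y,\,|y|^2\big)\le4\kappa\,u\,\|A_t\|_{HS}.
$$
Let $0<t\le t_0:=e^{-4\kappa}$. The function $a/\log a$ increases on $[e,\infty)$, so every eigenvalue $a>e$ of $A_t$ satisfies $a\le\log a/(t\log(1/t))$. Therefore
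\begin{equation}\label{hs}
\|A_t\|_{HS}\le e\sqrt n+\frac{u(t)}{4\kappa t}.
\end{equation}
It follows that $u'\le2\kappa e\sqrt n+u/(2t)$ a.e., that is, $(u/\sqrt t)'\le2\kappa e\sqrt{n/t}$. Since $u/\sqrt t\to0$ as $t\to0$, we get $u\le4\kappa e\sqrt n\,t$. By \eqref{hs}, $\|A_t\|_{HS}\le2e\sqrt n$.

Let $\psi(t)=\log\int e^{-t|y|^2/2}d\nu$. By \eqref{quad}, $\psi''=\frac14\Var_{\hat\nu_t}|y|^2\le4\kappa e^2n$ on $[0,t_0]$. For $t\ge t_0$ we have $\psi\le0$ and $\int|y|^2d\nu\le n\le nt/t_0$. Hence, for all $t\ge0$,
$$
\psi(t)\le-\frac t2\int|y|^2d\nu+C'nt^2 .
$$
The entropy inequality $-\frac t2\int|y|^2d\lambda\le H(\lambda|\nu)+\psi(t)$, optimized in $t$, now gives \eqref{lower}.

Next let $\nu\in\cN$, and assume as we may that $m_2(\lambda)<\infty$. Let $P$ be the spectral projection $\mathbf 1_{\{A_\nu\le K\}}$. Let $\bar\nu$ and $\bar\lambda$ be the images of $\nu\otimes\nu$ and $\lambda\otimes\lambda$ under $(y,y')\mapsto P(y-y')/\sqrt{2K}$. Then $\bar\nu$ is symmetric and log-concave with covariance at most $I$, and $H(\bar\lambda|\bar\nu)\le2H(\lambda|\nu)$. Moreover
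$$
Km_2(\bar\lambda)\le m_2(\lambda),\qquad Km_2(\bar\nu)\ge m_2(\nu)-\Theta(K).
$$
By \eqref{lower}, the lemma holds with $\omega(v)=\inf_K\big(\Theta(K)+CK\sqrt{2v}\big)$.
\end{proof}

The second lemma rests on the convexity of relative entropy along interpolations of maps \cite{Mc,AGS,Kol}.

\begin{lemma}\label{midpoint}
Let $\nu\in\cN$ have a density, and let $X$ have a positive density $\lambda$. Let $T$ and $R$ be both convex gradients or both triangular. Assume that $T_\#\lambda=\nu$ and that $H:=H(R_\#\lambda|\nu)$ is finite. Then
\begin{equation}\label{mid1}
\|T(X)-R(X)\|^2\le2\big(m_2(R_\#\lambda)-m_2(\nu)\big)+4\,\omega(H/n),
\end{equation}
and the nonnegative function
$$
\Delta=\log\det D\Big(\frac{T+R}2\Big)-\frac12\log\det DT-\frac12\log\det DR
$$
satisfies $E\Delta(X)\le H/2$.
\end{lemma}

\begin{proof}
Write $\nu=e^{-V}$ with $V$ convex, and put $S=(T+R)/2$. For $U\in\{T,R,S\}$ we have $\det DU>0$ a.e. By (A), the function
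$$
e_U=V\circ U-\log\det DU+\log\lambda
$$
equals $\log\big(dU_\#\lambda/d\nu\big)\circ U$, so its integral with respect to $\lambda$ is $H(U_\#\lambda|\nu)$. The convexity of $V$ gives $e_S\le\frac12(e_T+e_R)-\Delta$. Therefore
$$
0\le H(S_\#\lambda|\nu)\le H/2-E\Delta(X).
$$
This is the second claim. By Lemma \ref{variance} it also gives $\|S(X)\|^2\ge m_2(\nu)-\omega(H/n)$, and \eqref{mid1} follows from the identity $|T-R|^2=2|T|^2+2|R|^2-4|S|^2$.
\end{proof}

We enlarge $M$ so that $M\ge1$ and $m_2\le M$ on $\cN$. Since $t\mapsto m_2(\hat\nu_t)$ is nonincreasing, and by Jensen's inequality,
\begin{equation}\label{tilt}
m_2(\hat\nu_t)\le m_2(\nu),\qquad\frac{d\hat\nu_t}{d\nu}\le e^{tMn/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{near}]
We may add the same small independent Gaussian vector to $Y$ and $Y'$. This preserves $Y-Y'$ and the strict inequalities of the hypothesis. So we assume that $\nu$ has a smooth positive density.

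Let $Z$ be a standard Gaussian vector independent of $(X,Y,Y')$, and put $G=X+\sqrt s\,Z$. For $0<t\le1$ let $F_t$ be the Brenier map from $\rho^s$ to $\hat\nu_t$. By (B) it is Lipschitz with constant $L=(st)^{-1/2}$.

\smallskip
\emph{Step 1: perturbation of the source.} Let $U$ be a function of $(X,Y,Y')$ with $\|U\|\le1$. Let $\lambda$ be the law of $G_U=G+t\sqrt s\,U$, and let $T_U$ be the Brenier map from $\lambda$ to $\nu$. We claim that
\begin{equation}\label{step1}
\|T_U(G_U)-F_t(G)\|\le a(t):=\sqrt t+\big(6\sqrt{Mt}+4\omega(Mt)\big)^{1/2}.
\end{equation}
Given $(X,U)$, the vectors $G_U$ and $G$ are Gaussian with covariance $sI$. The convexity of relative entropy therefore gives $H(\lambda|\rho^s)\le nt^2/2$. Taking images under $F_t$ and using \eqref{tilt}, we obtain
$$
H\big((F_t)_\#\lambda\,|\,\nu\big)\le nt^2/2+tMn/2\le Mtn .
$$
We also have $\|F_t(G_U)-F_t(G)\|\le Lt\sqrt s=\sqrt t$. With \eqref{tilt}, this shows that $m_2((F_t)_\#\lambda)\le m_2(\nu)+3\sqrt{Mt}$. Now \eqref{step1} follows from \eqref{mid1}, applied to $T_U$ and $F_t$.

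\smallskip
\emph{Step 2: the noise hardly changes the optimal value.} Let $\sigma_1,\dots,\sigma_n\in[0,L]$ be the eigenvalues of $DF_t(G)$. By (A), and because Gaussian measures maximize entropy for a given second moment,
$$
E\sum_i\log(1+\sigma_i)=h\big(G+F_t(G)\big)-h(\rho^s)\le n\big(C_M+\eta\log(1/s)\big),
$$
where $C_M>0$ depends only on $M$. By concavity $\sigma_i\le L\log(1+\sigma_i)/\log(1+L)$, and $\log(1+L)\ge\frac12\log(1/s)$. Gaussian integration by parts then gives
$$
\ip Z{F_t(G)}=\frac{\sqrt s}n\,E\sum_i\sigma_i\le\frac1{\sqrt t}\Big(2\eta+\frac{2C_M}{\log(1/\eta)}\Big).
$$
Let $T_0$ be the Brenier map from $\rho^s$ to $\nu$. Applying \eqref{step1} with $U=0$, we find
$$
\ip Z{T_0(G)}\le b(\eta):=\inf_{0<t\le1}\Big[a(t)+\frac1{\sqrt t}\Big(2\eta+\frac{2C_M}{\log(1/\eta)}\Big)\Big].
$$
Since $a(0+)=0$, we have $b(\eta)\to0$ as $\eta\to0$. The pair $(X,T_0(G))$ is a coupling of $\rho$ and $\nu$, so
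\begin{equation}\label{step2}
c(\rho^s,\nu)=\ip X{T_0(G)}+\sqrt s\,\ip Z{T_0(G)}\le c(\rho,\nu)+\sqrt s\,b(\eta).
\end{equation}

\emph{Step 3: conclusion.} Let $U$ be as in Step 1. We have $\ip ZY=0$, the coupling $(G_U,T_U(G_U))$ is optimal, and $(G,T_U(G_U))$ is a coupling of $\rho^s$ and $\nu$. Hence
$$
\ip XY+t\sqrt s\,\ip UY=\ip{G_U}Y\le\ip{G_U}{T_U(G_U)}\le c(\rho^s,\nu)+t\sqrt s\,\ip U{T_U(G_U)}.
$$
The hypothesis on $\ip XY$, together with \eqref{step2} and \eqref{step1}, yields
$$
\ip U{Y-F_t(G)}\le\frac{\eta+b(\eta)}t+a(t).
$$
The same inequality holds for $Y'$ with $-U$ in place of $U$. If $\|Y-Y'\|\ne0$, take $U=(Y-Y')/\|Y-Y'\|$ and add the two inequalities:
$$
\|Y-Y'\|\le2\,\frac{\eta+b(\eta)}t+2a(t).
$$
It remains to choose first $t$ and then $\eta$ small enough.
\end{proof}

\section{Monge-Kantorovitch problem for stationary fields}

The Monge-Kantorovitch problem for two fields consists in finding a joining which attains \eqref{cost}. Equivalently, the joining should maximize $m^{-1}E[X_0\cdot Y_0]$, and we denote the supremum by $c(\rho,\nu)$. The following condition plays the part of the spread measures of \cite{FU2}.

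\begin{definition}
A field $\rho$ is \emph{spread} if
$$
\limsup_{s\to0}\frac{h(\rho^s)}{\log(1/s)}\ge0 .
$$
\end{definition}

This says that the upper information dimension per site, measured with Gaussian noise, has its maximal value $m$. Every field with $h(\rho)>-\infty$ is spread. By \eqref{szego} and Fatou's lemma, so is every log-concave field with an a.e.\ invertible spectral density.

\begin{theorem}\label{monge}
Let $\rho$ be a spread field, and let $\nu$ be a log-concave field with absolutely continuous spectral measure. There is a unique optimal joining of $\rho$ and $\nu$, and it is carried by the graph of a stationary map $T$. If $X$ has law $\rho$ and $(X_B,Y^B)$ is any optimal coupling of $\rho_B$ and $\nu_B$, then
\begin{equation}\label{conv}
\lim_B\frac1{|B|}E\big|Y^B-T(X)_B\big|^2=0 .
\end{equation}
\end{theorem}

\begin{proof}
We first recall why optimal joinings exist and why, as in \cite{GNS},
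\begin{equation}\label{gns}
\lim_Bc(\rho_B,\nu_B)=c(\rho,\nu).
\end{equation}
Restricting joinings to $B$ gives $c(\rho_B,\nu_B)\ge c(\rho,\nu)$. Conversely, extend an optimal coupling of $\rho_B$ and $\nu_B$ to a coupling of $\rho$ and $\nu$, and average its shifts by the points of $B$. We obtain couplings of $\rho$ and $\nu$ for which $m^{-1}E[X_0\cdot Y_0]=c(\rho_B,\nu_B)$. They form a tight family whose limit points are joinings. The correlation passes to the limit because the marginals are fixed. This proves both assertions.

Next, the family $(\nu_B)$ is admissible. Indeed, split $f$ according to whether $\|f\|\le K$ or not. The covariance of $\nu_B$ becomes $A=A'+A''$, where
$$
0\le A'\le K,\qquad A''\ge0,\qquad\Tr A''=|B|\int_{\{\|f\|>K\}}\tr f .
$$
For $P=\mathbf 1_{\{A>2K\}}$ we get $\Tr PA\le K\Tr P+\Tr A''\le\frac12\Tr PA+\Tr A''$. Thus $\Tr PA\le2\Tr A''$, and admissibility follows from the integrability of $f$.

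Fix $\eps>0$, and take $\eta$ from Theorem \ref{near} with $M=1+m^{-1}\int|x_0|^2d\rho$. Since $\rho$ is spread, there is $s\in(0,\eta)$ with $h(\rho^s)\ge-\eta m\log(1/s)$. Since $h(\rho^s_B)\ge|B|h(\rho^s)$, condition \eqref{dim} holds for every $\rho_B$ with this same $s$. By \eqref{gns}, for large $B$ every optimal joining $(X,Y)$ satisfies
$$
\ip{X_B}{Y_B}=c(\rho,\nu)>c(\rho_B,\nu_B)-\eta\sqrt s .
$$

Let $(X,Y)$ and $(X,Y')$ be optimal joinings, realized so that $Y$ and $Y'$ are conditionally independent given $X$. The triple is stationary, so Theorem \ref{near} gives
$$
E|Y_0-Y_0'|^2=m\|Y_B-Y'_B\|^2\le m\eps^2 .
$$
As $\eps$ is arbitrary, $Y=Y'$ a.s. Hence the optimal joining is unique. Moreover $Y$ is conditionally independent of itself given $X$, so $Y=T(X)$, and $T$ is stationary because the joining is. Finally, Theorem \ref{near} applied to $T(X)_B$ and $Y^B$ gives \eqref{conv}.
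\end{proof}

\section{Polar factorization and structure of log-concave fields}\label{sec-polar}

When both fields are log-concave, Theorem \ref{monge} can be applied in both directions. This gives a canonical isomorphism, and with it the stationary form of the polar factorization of \cite{Bre,FU2}.

\begin{theorem}\label{polar}
Let $\rho$ and $\nu$ be log-concave fields whose spectral measures have a.e.\ invertible densities. Then the optimal map $T$ is an isomorphism of $(W,\rho,\theta)$ onto $(W,\nu,\theta)$, and its inverse is the optimal map from $\nu$ to $\rho$.

Every stationary map $U$ with $U_\#\rho=\nu$ factors as $U=T\circ R$, where $R$ is stationary and preserves $\rho$. Among all stationary maps $R'$ preserving $\rho$, the map $R$ is the unique minimizer of $\int|U_0-R'_0|^2d\rho$.
\end{theorem}

\begin{proof}
Both fields are spread, so the unique optimal joining is a graph over each of its marginals. Put $R=T^{-1}\circ U$. For any $R'$ as in the statement, $(R',U)_\#\rho$ is a joining of $\rho$ and $\nu$. It is optimal exactly when $U=T\circ R'$ a.s., that is, when $R'=R$.
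\end{proof}

We now drop the spectral hypothesis. Let $Y$ have a log-concave law $\nu$. Choose a symmetric Lebesgue null subset of the torus which carries the singular part of the spectral measure. The associated spectral projection of the shift splits the field as
$$
Y=Y^{\rm ac}+Y^{\rm sing},
$$
where the first term has absolutely continuous spectrum and the second has singular spectrum. Both are $L^2$ limits of finite linear filters of $Y$. In particular their laws $\nu^{\rm ac}$ and $\nu^{\rm sing}$ are log-concave.

\begin{theorem}\label{structure}
Let $\nu$ be any log-concave field.
\begin{enumerate}
\item The fields $Y^{\rm ac}$ and $Y^{\rm sing}$ are independent. The first is Bernoulli and the second has zero Kolmogorov-Sinai entropy.
\item The optimal joining of $\mu$ and $\nu$ is unique. It is given by $Y=T(X)+Y^{\rm sing}$, where $T$ is the optimal map from $\mu$ to $\nu^{\rm ac}$ and $Y^{\rm sing}$ is independent of $X$.
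\item The following are equivalent: the spectral measure of $\nu$ is absolutely continuous; the optimal joining of $\mu$ and $\nu$ is given by a map; $\nu$ is Bernoulli.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{monge}, $\nu^{\rm ac}$ is a factor of $\mu$. The first assertion follows from (E).

In any joining $(X,Y)$ of $\mu$ and $\nu$, the field $Y^{\rm sing}$ is independent of $X$, again by (E). Hence
$$
m^{-1}E[X_0\cdot Y_0]=m^{-1}E[X_0\cdot Y_0^{\rm ac}]\le c(\mu,\nu^{\rm ac}),
$$
with equality if and only if $Y^{\rm ac}=T(X)$. By the first assertion, the sum of $T(X)$ and an independent copy of $Y^{\rm sing}$ has law $\nu$, so equality is attained. This proves the second assertion.

For the third, an absolutely continuous spectrum gives an optimal map by Theorem \ref{monge}. An optimal map makes $\nu$ a factor of $\mu$, hence Bernoulli. A Bernoulli field is a factor of $\mu$, so its spectrum is absolutely continuous.
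\end{proof}

\section{Strong solutions of the Monge-Amp\`ere equation}\label{sec-MA}

In infinite volume the derivative of the transport map is not a Hilbert-Schmidt perturbation of the identity, and another determinant is needed. Let $\cM$ be the algebra of $\mu$-essentially bounded measurable families $K(x)$ of operators on $\ell^2(\Z^d;\mathbb C^m)$ whose $m\times m$ blocks satisfy
$$
K_{jk}(\theta^lx)=K_{j+l,k+l}(x).
$$
This is a finite von Neumann algebra with trace $\tau(K)=\int\tr K_{00}\,d\mu$. The entries $K_{jk}$ extend to continuous maps from $L^1(\cM,\tau)$ to $L^1(\mu)$, and they determine $K$.

A positive $K\in L^1(\cM,\tau)$ is a family of positive self-adjoint operators whose form domains contain the finitely supported sequences. Its Fuglede-Kadison determinant is $\exp\tau(\log K)$, where $\tau(\log K)\in[-\infty,\infty)$. For positive $K,K'\in L^1$ and $\delta>0$ we have Klein's inequality
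\begin{equation}\label{klein}
\tau\log(K'+\delta)\le\tau\log(K+\delta)+\tau\big((K+\delta)^{-1}(K'-K)\big).
\end{equation}
Thus $\tau\log(\cdot+\delta)$ is concave and weakly upper semicontinuous on the positive cone.

\begin{definition}
A stationary map $U$ with $U_0\in L^2(\mu)$ is \emph{monotone} if there is a positive $J\in L^1(\cM,\tau)$ such that $\partial_kU_j=J_{jk}$ in the Sobolev sense for all $j,k$. We call $J$ the Jacobian of $U$.
\end{definition}

\begin{theorem}\label{MA}
Let $\nu$ be a log-concave field with absolutely continuous spectral measure, and let $T$ be the optimal map from $\mu$ to $\nu$. Then $T$ is monotone, and it is the only monotone map which sends $\mu$ to $\nu$. Its Jacobian satisfies
\begin{equation}\label{MAeq}
\tau(\log J)=h(\nu)-h(\mu),
\end{equation}
the value $-\infty$ being allowed. If $h(\nu)>-\infty$, then moreover
\begin{equation}\label{MApoint}
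\frac1{|B|}\log\frac{\nu_B\big(T(x)_B\big)\,\det J_B(x)}{\mu_B(x_B)}\longrightarrow0\quad\text{in }L^1(\mu).
\end{equation}
\end{theorem}

Without uniform convexity, Caffarelli's theorem gives no bound on the finite dimensional Jacobians. The next lemma takes its place.

\begin{lemma}\label{ui}
Let $\cN$ be admissible and let $\eps>0$. There is $L$ such that, for every $\nu\in\cN$ with a smooth positive density, the Brenier map $T$ from $\mu_n$ to $\nu$ satisfies
$$
DT=J'+J'',\qquad0\le J'\le L,\qquad J''\ge0,\qquad\int\Tr J''\,d\mu_n\le\eps n .
$$
\end{lemma}

\begin{proof}
Let $F$ be the Brenier map from $\mu_n$ to $\hat\nu_t$, so that $0<DF\le t^{-1/2}$. Put $\beta=\omega(Mt)$. By \eqref{tilt} we have $H(\hat\nu_t|\nu)\le Mtn$. Jensen's inequality and Lemma \ref{variance} improve this to
$$
H(\hat\nu_t|\nu)\le\frac{tn}2\big(m_2(\nu)-m_2(\hat\nu_t)\big)\le\frac{tn\beta}2 .
$$
Lemma \ref{midpoint} therefore gives $\|T-F\|\le2\sqrt\beta$ and $E\Delta\le tn\beta/4$.

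Let $a_1,\dots,a_n$ be the eigenvalues of $Q=DF^{-1/2}\,DT\,DF^{-1/2}$. Then
$$
\Delta=\sum_i\log\frac{1+a_i}{2\sqrt{a_i}}=-\frac12\sum_i\log\Big(1-\Big(\frac{1-a_i}{1+a_i}\Big)^2\Big)\ge\frac18\sum_i(1-a_i)_+^2 .
$$
By Cauchy-Schwarz, $E\sum_i(1-a_i)_+\le n\sqrt{2t\beta}$. Define $J'=DF^{1/2}\min(Q,1)DF^{1/2}$. Then $0\le J'\le DT$ and $J'\le DF\le t^{-1/2}$, and
$$
E\Tr(DF-J')\le t^{-1/2}E\sum_i(1-a_i)_+\le n\sqrt{2\beta}.
$$
Gaussian integration by parts, justified by a cutoff because the Jacobians are positive, gives
$$
E\Tr(DT-DF)=E\big[x\cdot(T-F)\big]\le2n\sqrt\beta .
$$
Thus $J''=DT-J'$ satisfies $E\Tr J''\le4n\sqrt\beta$, and it suffices to take $t$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MA}]
As in \cite{FU2}, one inequality in \eqref{MAeq} comes from convex combinations of finite dimensional solutions, and the other from a change of variables.

\smallskip
\emph{Existence of the Jacobian.} Let $T^B$ be the Brenier map from $\mu_B$ to $\nu_B^r$. By \eqref{conv} and (A), we can choose $r=r_B\in(0,1]$ so small that $\|T^B(x_B)-T(x)_B\|\to0$. If $\ell$ is the side of $B$, there are $|B|$ tilings of $\Z^d$ by translates of $B$ along a coset of $\ell\Z^d$. For each tiling, apply $T^B$ in every tile, and let $U^B$ be the mean of the $|B|$ maps so obtained. Then $U^B$ is stationary, and by Jensen's inequality
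$$
\int|U^B_0-T_0|^2d\mu\le m\|T^B(x_B)-T(x)_B\|^2\longrightarrow0 .
$$
The map $U^B$ is monotone. Its Jacobian $J^{[B]}$ is the mean of $|B|$ block diagonal operators whose blocks are copies of $DT^B$.

By Lemma \ref{ui}, for every $\eps$ there is $L$ such that all the $J^{[B]}$ lie within $L^1$ distance $m\eps$ of the ball of radius $L$ of $\cM$. This ball is weakly compact in $L^2(\cM,\tau)$, hence in $L^1(\cM,\tau)$. So the sequence $(J^{[B]})$ is relatively weakly compact in $L^1$. Let $J\ge0$ be the weak limit of a subsequence. Passing to the limit in the integration by parts formulas gives $\partial_kT_j=J_{jk}$. Hence $T$ is monotone.

\smallskip
\emph{Lower bound.} The block diagonal operators are integrable with respect to the algebra of $\ell\Z^d$-covariant families, with the trace $|B|^{-1}\sum_{j\in B}\int\tr K_{jj}\,d\mu$. This trace extends $\tau$, and \eqref{klein} holds for it too. By concavity and (A),
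$$
\tau\log\big(J^{[B]}+\delta\big)\ge\frac1{|B|}E\log\det DT^B=\frac{h(\nu_B^r)-h(\mu_B)}{|B|}\ge h(\nu)-h(\mu).
$$
By weak upper semicontinuity the same lower bound holds for $\tau\log(J+\delta)$. Letting $\delta\to0$ gives $\tau(\log J)\ge h(\nu)-h(\mu)$.

\smallskip
\emph{Upper bound.} We may assume that $\tau(\log J)>-\infty$. By \eqref{jensen}, $\det J_B>0$ a.s. For almost every value of $x$ outside $B$, the map $x_B\mapsto T(x)_B$ is in $W^{1,1}_{\rm loc}$ and has the symmetric positive derivative $J_B$. It is therefore a convex gradient. Conditioning decreases entropy, so (A) and \eqref{jensen} give
\begin{equation}\label{upper}
h(\nu_B)-h(\mu_B)\ge E\log\det J_B\ge|B|\,\tau(\log J).
\end{equation}
Dividing by $|B|$ and passing to the limit proves \eqref{MAeq}.

Suppose that $h(\nu)>-\infty$. By \eqref{upper} and \eqref{MAeq}, the nonnegative difference between the two sides of \eqref{jensen}, for $K=J$, has expectation $o(|B|)$. The ergodic theorem then gives $|B|^{-1}\log\det J_B\to\tau(\log J)$ in $L^1$. By (D), the functions $-|B|^{-1}\log\nu_B(T(x)_B)$ and $-|B|^{-1}\log\mu_B(x_B)$ converge in $L^2$ to $h(\nu)$ and $h(\mu)$. This proves \eqref{MApoint}.

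\smallskip
\emph{Uniqueness.} Let $U$ be monotone with $U_\#\mu=\nu$, and let $R=E[U_B\,|\,x_B]$. The Sobolev derivative of $R$ is symmetric and positive, so $R$ is a convex gradient, hence a Brenier map. By stationarity and martingale convergence, $\|R-U_B\|\to0$. Consequently
$$
m^{-1}E[x_0\cdot U_0]=\ip{x_B}R=c(\mu_B,R_\#\mu_B)\ge c(\mu_B,\nu_B)-\|R-U_B\| .
$$
By \eqref{gns}, $U$ defines an optimal joining, and Theorem \ref{monge} gives $U=T$.
\end{proof}

The exact defect in Talagrand's inequality, found in \cite{FU2} for log-concave densities, has the following form per site.

\begin{corollary}
Under the hypotheses of Theorem \ref{MA}, if $h(\nu)>-\infty$, then
$$
\frac12d^2(\mu,\nu)=\lim_B\frac{H(\nu_B|\mu_B)}{|B|}+\tau\big(\log J-J+1\big).
$$
\end{corollary}

\begin{proof}
The limit equals $\frac12E|T_0|^2-\frac m2+h(\mu)-h(\nu)$. Integration by parts gives $E[x_0\cdot T_0]=\tau(J)$, so $\frac12d^2(\mu,\nu)=\frac12E|T_0|^2+\frac m2-\tau(J)$. Now use \eqref{MAeq} and $\tau(1)=m$.
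\end{proof}

\subsection{Application to Gaussian fields}

Let $m=1$, and let $\nu$ be Gaussian with spectral density $f$. The linear filter with symbol $\sqrt f$ is monotone and sends $\mu$ to $\nu$, so it is $T$. Equation \eqref{MAeq} becomes the Kolmogorov-Szeg\H o formula
$$
h(\nu)=h(\mu)+\frac12\int\log f .
$$

This example also shows that the spread condition cannot be relaxed to any smaller lower bound on the dimension. Suppose that $f$ is the indicator of a symmetric set of measure $1-\eps$. Then $h(\nu^s)/\log(1/s)\to-\eps/2$. The component of $X$ on the complementary frequencies is independent of $T(X)$. Hence the unique optimal joining of $\nu$ and $\mu$ is not a graph over $\nu$.

\section{Causal solutions of the Monge-Amp\`ere equation}\label{sec-causal}

In this section $d=m=1$, and the index is viewed as time. The triangular maps play the role that It\^o calculus has in \cite{FU2}. Let $Y$ be a stationary process with law $\nu$ and $h(\nu)>-\infty$. Write $h_n$ for the entropy of $(Y_1,\dots,Y_n)$. The increments $h_{k+1}-h_k$ decrease to $h(\nu)$. So the mutual information between a block and its past is
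\begin{equation}\label{info}
I_n=\lim_{k\to\infty}(h_n+h_k-h_{n+k})=h_n-nh(\nu)=o(n).
\end{equation}
Since $I_1$ is finite, the conditional law of $Y_t$ given $Y_{<t}$ has a density. Let $q(Y_{<t},\cdot)$ be the increasing map which sends $\mu_1$ to this law. The relation
$$
Y_t=q(Y_{<t},\xi_t)
$$
defines the \emph{innovations} $\xi_t$. Each $\xi_t$ is a standard Gaussian variable, is a function of $Y_{\le t}$, and is independent of $Y_{<t}$. Thus $\xi$ has law $\mu$. The question is whether $Y$ can be recovered from $\xi$.

\begin{theorem}\label{wiener}
For a nonzero log-concave stationary process $Y$, the following are equivalent.
\begin{enumerate}
\item The spectral measure has a density $f$, and $\int\log f>-\infty$.
\item The remote past $\bigcap_t\sigma(Y_{\le t})$ is trivial.
\item $h(\nu)>-\infty$, and $\sigma(Y_{\le t})=\sigma(\xi_{\le t})$ for every $t$, up to null sets.
\end{enumerate}
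\end{theorem}

\begin{proof}
The third condition implies the second by the zero-one law. The second implies that the closed linear spans of the variables $Y_{\le t}$ have trivial intersection. By Kolmogorov's theorem on linear prediction, this is the first condition.

Assume the first condition. Then $h(\nu)>-\infty$ by \eqref{szego}, so the innovations are defined. Let $\nu_n$ be the law of $(Y_1,\dots,Y_n)$, and let $K$ be the triangular map which sends $\mu_n$ to $\nu_n$. Given the past $p=Y_{\le0}$, the recursion $Y_t=q(Y_{<t},\xi_t)$ expresses $(Y_1,\dots,Y_n)$ as $K^p(\xi_1,\dots,\xi_n)$. The map $K^p$ is triangular and sends $\mu_n$ to the conditional law $\nu_n^p$.

The family $(\nu_n)$ is admissible, as was shown in the proof of Theorem \ref{monge}. By \eqref{mid1},
$$
\frac1n\int|K^p-K|^2d\mu_n\le2\big(m_2(\nu_n^p)-m_2(\nu_n)\big)+4\,\omega\big(H(\nu_n^p|\nu_n)/n\big).
$$
We average over $p$, which is independent of $\xi_1,\dots,\xi_n$. The first term on the right has mean zero, and the mean of $H(\nu_n^p|\nu_n)$ is $I_n$. Since $\omega$ is concave, \eqref{info} gives
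$$
\frac1n\sum_{t=1}^nE\big|Y_t-K_t(\xi_1,\dots,\xi_t)\big|^2\le4\,\omega(I_n/n)\longrightarrow0 .
$$
By stationarity, every term of the sum is at least $E\big|Y_0-E[Y_0|\xi_{\le0}]\big|^2$. Hence $Y_0$ is a function of $\xi_{\le0}$, and the third condition follows.
\end{proof}

The causal solution and the optimal solution are related in the same way as on the Wiener space.

\begin{corollary}
Under the conditions of Theorem \ref{wiener}, the causal map $\xi\mapsto Y$ equals $T\circ R$, where $T$ is the optimal map and $R$ is an automorphism of $(W,\mu,\theta)$. The two Jacobians have the same determinant:
$$
E\log\partial_\xi q(Y_{<0},\xi_0)=\tau(\log J)=h(\nu)-h(\mu).
$$
\end{corollary}

\begin{proof}
Since $f>0$ a.e., Theorem \ref{polar} applies. The causal map is invertible by Theorem \ref{wiener}, so $R$ is invertible. By \eqref{info}, the conditional entropy of $Y_0$ given its past is $h_1-I_1=h(\nu)$. By (A) it also equals $h(\mu)+E\log\partial_\xi q(Y_{<0},\xi_0)$. The result now follows from \eqref{MAeq}.
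\end{proof}

\end{document}
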